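\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\HM{\mathit{HM}}
\newcommand\SFH{\mathit{SFH}}
\newcommand\Yb{\bar Y}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}
\newcommand\ba{\boldsymbol\alpha}
\newcommand\bb{\boldsymbol\beta}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The link surgery spectral sequences agree]{The link surgery spectral sequences in monopole and Heegaard Floer homology agree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

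\begin{abstract}
To a framed link in a closed 3-manifold, Ozsv\'ath and Szab\'o associated a spectral sequence in Heegaard Floer homology, and Bloom associated one in monopole Floer homology. We prove that they are isomorphic: over $\F_2$, the underlying hypercube complexes are filtered homotopy equivalent. In particular, the two spectral sequences from reduced Khovanov homology to the Floer homology of the branched double cover agree, and every page of the monopole version can be computed by an algorithm. The proof filters the monopole complex by the regions of a nice Heegaard multi-diagram, and shows that the filtration forces the differential to count empty polygons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Monopole Floer homology and Heegaard Floer homology assign isomorphic groups to a closed 3-manifold \cite{klt,cgh,taubes}. Each theory also has structure at the level of chain complexes, about which the isomorphism is silent. The basic example is the link surgery spectral sequence. In Heegaard Floer homology it is due to Ozsv\'ath and Szab\'o \cite{osz}, and its differentials count holomorphic polygons. In monopole Floer homology it is due to Bloom \cite{bloom}, and its differentials count Seiberg--Witten solutions over permutohedra of metrics. Both specialize to a spectral sequence from Khovanov homology to the Floer homology of the branched double cover.

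The two constructions have the same first and last pages, and Section 10 of \cite{bloom} gives a dictionary between them. The objective of this paper is to turn that dictionary into a theorem. This requires more than a comparison of cobordism maps, since the higher differentials are built from homotopies between such maps.

The Heegaard Floer side is understood combinatorially. Lipshitz, Ozsv\'ath, and Thurston compute the spectral sequence of a branched double cover by bordered methods \cite{lot2}. On the gauge-theoretic side, the closest work concerns a single 3-manifold and instanton homology. Li and Ye \cite{ly} use surgery and bypass triangles to bound sutured Floer homology by that of a tangle complement. Baldwin, Li, and Ye \cite{bly} apply this with one strand in each region of a Heegaard diagram. The recent paper \cite{hfkkhi} puts a differential on the Heegaard generators which computes sutured instanton homology. We borrow the idea of drilling through every region from \cite{bly}, and our Proposition \ref{prop:bound} is a version of the inequality in \cite{ly}. What is new is a filtration on the entire hypercube, and the identification of all of its differentials.

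\subsection{Statement of results}
All groups have coefficients in $\F=\F_2$. Let $L$ be an $l$-component framed link in a closed, connected, oriented 3-manifold $Y$. For $I\in\{0,1\}^l$, let $Y(I)$ be the corresponding surgery, and let $w(I)$ be the sum of the coordinates of $I$. Write
\[
X^{\HM}(Y,L)=\bigoplus_I \widetilde{C}(Y(I)),\qquad X^{\mathit{HF}}(Y,L)=\bigoplus_I \widehat{\mathit{CF}}(Y(I))
\]
for the complexes of \cite[Section 8]{bloom} and \cite[Section 4]{osz}. Here $\widetilde C$ is the mapping cone of $U$ on the ``to'' monopole complex, and its homology is $\widetilde{\HM}$. Both complexes are filtered by the poset $\{0,1\}^l$, and hence by the weight $w$.

\begin{theorem}\label{thm:main}
For every framed link $L\subset Y$, the complexes $X^{\HM}(Y,L)$ and $X^{\mathit{HF}}(Y,L)$ are homotopy equivalent as complexes filtered by $\{0,1\}^l$. In particular, the two link surgery spectral sequences are isomorphic from the $E^1$ page on, by an isomorphism that preserves weight.
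\end{theorem}

For a link in $S^3$, let $\Sigma(L)$ denote the branched double cover.

\begin{theorem}\label{thm:kh}
For every link $L\subset S^3$, Bloom's spectral sequence from the reduced Khovanov homology of $L$ to $\widetilde{\HM}(-\Sigma(L))$ is isomorphic to the Ozsv\'ath--Szab\'o spectral sequence converging to $\widehat{\mathit{HF}}(-\Sigma(L))$. The isomorphism preserves the homological grading.
\end{theorem}

Bloom asked for a combinatorial description of his higher pages \cite[Section 9.3]{bloom}. The proof supplies one for all framed links.

\begin{corollary}\label{cor:alg}
The filtered homotopy type of $X^{\HM}(Y,L)$ is computed by counting empty bigons, rectangles, and triangles in a Heegaard multi-diagram. In particular, every page of the monopole link surgery spectral sequence is algorithmically computable.
\end{corollary}

\subsection{Philosophy and future directions}
A holomorphic polygon covers each region of a Heegaard diagram non-negatively. In a nice diagram, this fact and the index formula determine the whole hypercube. Monopoles have no evident analogue of positivity, so we manufacture one. A knot passing through a region has a surgery triangle, and two spin$^c$ components of one map in that triangle play the roles of $1$ and of a variable $v$. Doing this for all regions at once lifts the monopole hypercube to a complex over a polynomial ring. The exponents of the variables are then the multiplicities of a domain. We show that this complex has exactly one cell for each Heegaard generator, and that each empty polygon contributes. No other term is allowed by the gradings.

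The known isomorphism enters only through graded dimensions of 3-manifold groups and the vanishing of $U$. We do not claim that our equivalence is canonical, or that it respects the quantum grading on Khovanov homology. We also do not treat the $U$-equivariant versions, or the integral spectral sequence of Qiu and Ye \cite{qy}. It would be interesting to do so.

\section{Hypercubes and closures}\label{sec:cubes}

A \emph{cube} is a complex $\bigoplus_I C_I$ whose differential has components $D^I_{I'}$ for $I\le I'$. An \emph{equivalence} is a filtered chain map which is a quasi-isomorphism at every vertex. Over $\F$, an equivalence is a filtered homotopy equivalence.

Throughout, $\Yb$ is a closed 3-manifold containing a connected, non-separating surface $R$ of genus $g\ge3$. All surgeries avoid $R$. We consider only spin$^c$ structures with $\langle c_1,R\rangle=2g-2$, and write $C(\Yb)$ and $\HM(\Yb)$ for this part of the monopole Floer complex and its homology. There are no reducibles. The groups are finite dimensional, and are graded by homotopy classes of plane fields. We use the following facts.

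\smallskip\noindent\textbf{(M1)} \cite[Sections 4, 5, 7]{bloom}
A framed link gives a cube $C(\Yb,L)$, well defined up to equivalence. Any coordinate may be extended from $\{0,1\}$ to $\{0,1,\infty\}$. Analytic data on a face extend to the whole lattice, since the space of choices is contractible. The component $D^I_{I'}$ is a finite sum of maps $D_\fs$ over spin$^c$ structures on the 2-handle cobordism $W_{II'}$. The degree of $D_\fs$ exceeds that of the cobordism map by $w(I')-w(I)-1$.

The identity $D^2=0$ is proved by counting ends of moduli spaces, so it can be refined. Suppose that every vertex has $b_1=1$. Then $\fs$ is determined by its restrictions to the two sides of any intermediate vertex, and the identity holds for each $\fs$ separately. There is one exception. If a coordinate passes from $0$ to $\infty$, then $W_{II'}$ contains a sphere of square $-1$, and the identity holds for the sum over $\fs$ and its reflection in that sphere.

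\smallskip\noindent\textbf{(M2)} \cite[Section 5]{kmos}, \cite[Section 6]{bloom}
For a framed knot with surgeries $\Yb_n$, the total cobordism maps form an exact triangle
\[
\HM(\Yb)\xrightarrow{F}\HM(\Yb_n)\xrightarrow{\theta}\HM(\Yb_{n+1})\xrightarrow{G}\HM(\Yb).
\]
The cobordism for $\theta$ is a 2-handle on a $(-1)$-framed meridian. On the chain level, the lattice $\{0,1,\infty\}$ gives a quasi-isomorphism from the cone of any one map to the third complex. The same holds with the local coefficients defined by a real 1-cycle in the knot complement.

\smallskip\noindent\textbf{(M3)} \cite{km}
Cobordism maps are diffeomorphism invariant and satisfy the composition law. Blowing up, with $c_1$ equal to $\epsilon$ on the exceptional sphere, multiplies a map by $U^{(\epsilon^2-1)/8}$. If $R$ can be compressed, then $\HM(\Yb)=0$, with any local coefficients. A cobordism induces zero if it contains a closed surface $S$ with $S\cdot S>2g(S)-2\ge0$.

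\smallskip
Recall that a \emph{closure} of a balanced sutured manifold $M$ is formed by attaching an auxiliary product piece along the sutures and then gluing the two resulting boundary components, both copies of $R$ \cite{km2}. Attaching product 1-handles to $M$ does not change the closures of large genus. The closures of $Y$ minus a ball are the manifolds $Y\# Z$, with $Z$ a mapping torus of $R$. We state the comparison with sutured Floer homology \cite{juhasz} in the form we need.

\begin{theorem}\label{thm:compare}
Let $\Yb$ be a closure of the sutured manifold $M$ with admissible diagram $\cD$. Each generator $x$ of $\cD$ has a degree $\gr(x)$ in the grading set of $\Yb$, with underlying spin$^c$ structure $\ft(x)$, such that the following hold.
\begin{enumerate}
\item In each degree, $\HM(\Yb)$ is isomorphic to the part of $\SFH(\cD)$ spanned by generators of that degree. Moreover $U=0$ on $\HM(\Yb)$.
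\item The class $\ft(x)-\ft(y)$ is dual to the usual difference cycle of $x$ and $y$. On a product region of $M$ that is glued to itself, $\ft(x)$ is represented by the planes tangent to the fibers.
\item Suppose that diagrams differ by surgery on some attaching curves, and close them up by the same gluing. A domain $\phi$ from $x$ to $y$ in the multi-diagram determines a spin$^c$ structure $\fs(\phi)$ on the 2-handle cobordism, compatibly with concatenation. The degree shift of $\fs(\phi)$ takes $\gr(x)$ to $\gr(y)+\ind(\phi)$, where $\ind$ is the Maslov index.
\end{enumerate}
\end{theorem}

This combines published results. Lekili \cite{lekili} extends $\cD$ to a Heegaard diagram of $\Yb$ with a fixed tuple $\mathbf v$ of additional intersection points. In the form given by Baldwin and Sivek \cite[Section 3]{bs}, the map $x\mapsto[x\cup\mathbf v,0]$ is a quasi-isomorphism onto the part of $\mathit{CF}^+(\Yb)$ under consideration. The additional curves can be chosen away from the punctured tori in which surgeries take place. Parts (2) and (3) are then the standard properties of the generators $x\cup\mathbf v$ and of the grading of Huang and Ramos \cite{hr}. Finally, $\mathit{HF}^+$ is $U$-equivariantly isomorphic to monopole Floer homology \cite{cgh,taubes}, preserving the grading by plane fields \cite{ramos,cg}.

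We first replace the cone of $U$ by a closure, as anticipated in the introduction of \cite{bloom}.

\begin{proposition}\label{prop:tilde}
For any mapping torus $Z$ of $R$, the cubes $C(Y\# Z,L)$ and $X^{\HM}(Y,L)$ are equivalent.
\end{proposition}

\begin{proof}
Changing the monodromy by a non-separating Dehn twist is an edge of a surgery triangle whose third term has compressible $R$. By (M1)--(M3), it gives an equivalence of cubes. So we may take $Z=S^1\times R$. With a product metric, $Z$ has a single critical point $\mathfrak z$, which is irreducible and non-degenerate \cite{mst}.

Compose the 3-handle cobordism from $Y\#Z$ to $Y\sqcup Z$ with the punctured cylinder on $Y$ that defines $U$ in \cite[Section 8]{bloom}. Require all monopoles to be asymptotic to $\mathfrak z$ on the $Z$ end. These two steps are disjoint from the handles of $L$. They extend the lattice to $\{0,1\}^l\times\{0,1,2\}$, with layers $Y(I)\#Z$, $Y(I)$, and $Y(I)$.

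Add one auxiliary hypersurface, a copy of $Z$ parallel to the $Z$ end and enclosing the puncture. It meets exactly the hypersurfaces of the middle layer. This is the intersection pattern of $\{0,1\}^l\times\{0,1,\infty\}$ in \cite[Section 5]{bloom}, with $Z$ in place of the auxiliary 3-sphere. So the same polytopes of metrics and the same formulas apply, with no reducibles on the pieces containing $R$. The facet that breaks along the auxiliary hypersurface contributes a multiple of the coefficient of $\mathfrak z$ in $U\mathfrak z$. This is zero, since the grading has period $2g-2>2$. We therefore obtain a complex. Its last two layers form $X^{\HM}(Y,L)$, so we have a map of cubes
\[
\Phi:C(Y\#Z,L)\to X^{\HM}(Y,L).
\]

It remains to show that $\Phi$ is a quasi-isomorphism when $L$ is empty. For $Y=S^3$, both groups have rank one. Capping the $S^3$ end with a ball leaves the product cobordism on $Z$, so $\Phi$ is nonzero. The case $l=1$ shows that $\Phi$ commutes with the maps in surgery triangles. By the five lemma, if $\Phi$ is an isomorphism for two terms of a triangle, then it is for the third. Every closed 3-manifold is reached from $S^3$ in this way \cite{culler}.
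\end{proof}

\section{Nice multi-diagrams}\label{sec:nice}

This section concerns only Heegaard Floer homology. Present $(Y,L)$ by a surface $\Sigma$ with one boundary circle, obtained by removing a disc about the basepoint. It carries curves $\ba$, curves $\bb$, and for each component of $L$ a pair $\eta^i_0,\eta^i_1$. The curves of a pair meet once, at a point called a \emph{crossing}, and are disjoint from $\bb$ and the other pairs. Adding to $\bb$ the curves selected by $I$ gives a diagram $\cD(I)$ for $Y(I)$.

Number the quadrants at a crossing cyclically from $0$ to $3$, so that a polygon with a corner there has multiplicities satisfying $n_1+n_3-n_0-n_2=1$. Smoothing the crossing so as to merge quadrants $0$ and $2$ gives the curve $\eta^i_\infty$ for the third filling.

Call the multi-diagram \emph{nice} if it is admissible, each quadrant $0$ lies in the region meeting $\partial\Sigma$, and every other region is a bigon, a rectangle, or a triangle with one corner at a crossing. Nice multi-diagrams exist and can be found algorithmically. Indeed, take a nice bordered diagram for the link exterior \cite{sw,lot,zarev}, which is automatically admissible, and join each pair of arcs across a disc. By \cite{baldwin,roberts}, any multi-diagram computes $X^{\mathit{HF}}(Y,L)$.

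Domains always have multiplicity zero along $\partial\Sigma$. Let $\phi$ be a domain from a generator $x$ of $\cD(I)$ to a generator $y$ of $\cD(I')$, with corners at the $k=w(I')-w(I)$ crossings where $I$ and $I'$ differ. Sarkar's formula \cite{sarkar} reads
\begin{equation}\label{eq:index}
\ind(\phi)=e(\phi)+n_x(\phi)+n_y(\phi)+\sum\Big(\big(n_1-\tfrac12\big)\big(n_3-\tfrac12\big)-\tfrac12\Big).
\end{equation}
Here $e$ is the Euler measure and the sum is over those $k$ crossings. The product is the intersection number of the parts of $\partial\phi$ on $\eta_0^i$ and $\eta_1^i$. A polygon is rigid when $\ind(\phi)=1-k$.

A \emph{strip} is an embedded triangle consisting of a triangular region at quadrant $1$ or $3$, followed by a row of rectangles between $\eta^i_0$ and $\eta^i_1$. By an \emph{empty polygon} we mean an embedded bigon or rectangle in some $\cD(I)$, or a strip, which contains no points of $x$ or $y$ other than its corners.

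\begin{lemma}\label{lem:index}
Suppose that the multi-diagram is nice and every $Y(I)$ is a rational homology sphere. If $\phi\geq 0$ is nonzero, then $\ind(\phi)\ge1-k$, with equality exactly when $\phi$ is an empty polygon.
\end{lemma}

\begin{proof}
Each region of $\cD(I)$ away from $\partial\Sigma$ has non-negative Euler measure, and there are no periodic domains. So these regions are bigons and rectangles, and the case $k=0$ is \cite[Theorem 3.3]{sw}; see also \cite[Section 6]{oss}.

Let $k\ge1$. At each of the $k$ crossings we have $n_2=n_1+n_3-1$, and the triangular regions contribute $(2n_1+2n_3-1)/4$ to $e(\phi)$. The point of $x$ on $\eta^i_0$ and the point of $y$ on $\eta^i_1$ are corners, and contribute at least $1/2$ to $n_x+n_y$. All other contributions are non-negative. Thus \eqref{eq:index} gives $\ind(\phi)\ge\sum n_1n_3\ge0$, and equality with $1-k$ requires $k=1$ and $\ind(\phi)=0$.

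In that case $\phi$ covers no bigon and no triangle at another crossing. It has two acute corners and vanishes near the other points of $x$ and $y$. Its boundary on $\eta_0^i$ is therefore an embedded arc, and $(n_1,n_2,n_3)$ is $(1,0,0)$ or $(0,0,1)$. The regions along this arc are a triangle followed by rectangles. Each has exactly one edge on $\eta^i_0$, so they are distinct, and they form an empty strip $Q\le\phi$. Then $\phi-Q\geq0$ has no corner at a crossing and has index zero, so $\phi=Q$.
\end{proof}

Each empty polygon has one holomorphic representative. For a strip, this is accompanied by the usual small triangles on the translates of the other curves. We conclude:

\begin{corollary}\label{cor:hf}
Under the hypotheses of Lemma \ref{lem:index}, $X^{\mathit{HF}}(Y,L)$ is equivalent to the cube spanned by the generators of the $\cD(I)$, with differential counting empty polygons.
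\end{corollary}

We also need to know what happens when only one disc is left unpunctured.

\begin{lemma}\label{lem:disc}
Let $Q$ be an embedded closed disc which is a union of interior regions of a sutured diagram. Puncture all other regions. Then $\SFH$ has rank at most one in each spin$^c$ class. If $Q$ is an empty bigon or rectangle from $x$ to $y$, then the class of $x$ is $\{x,y\}$.
\end{lemma}

\begin{proof}
Two generators are in the same class when they are joined by a domain supported in $Q$. Enlarge $Q$ slightly, so that the attaching curves cut it in arcs. The generators in a class agree outside $Q$ and occupy the same arcs inside. Keep only these arcs, and close each one up over its own band. The resulting diagram has the same complex as the given class, and it represents a sutured ball. A sutured ball has Floer homology of rank at most one \cite{juhasz}. In the last case, the occupied arcs are the sides of $Q$.
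\end{proof}

\section{Tunnels and large surgeries}\label{sec:tunnels}

Let $\cD=(\Sigma,\ba,\bb)$ be a diagram for a balanced sutured manifold $M$ with $H_2(M)=0$, and let $p$ be a point in one of its regions. We construct a \emph{tunnel} at $p$ as follows.

Choose two arcs from $p$ to $\partial\Sigma$, the first disjoint from $\ba$ and the second from $\bb$. Delete a disc about $p$. Let $A_p$ be a collar of the new boundary circle, with core $\beta_p$. Extend the arcs radially across $A_p$ and close them up over two new bands, obtaining curves $\alpha_p$ and $\gamma_p$ respectively. Finally, add a punctured torus $T_p$ to the second band, and let $\gamma_p$ pass once over its handle.

Adding $\alpha_p$ and $\beta_p$ to $\cD$ amounts to a stabilization and the attachment of product handles. It does not change the generators or the closures. The curve $\gamma_p$, pushed off $\Sigma$, is a framed knot $J_p$ with meridian $\beta_p$. Replacing $\beta_p$ by the $n$-fold twist $\gamma_p(n)$ of $\gamma_p$ about $\beta_p$ performs $n$-surgery on $J_p$. For a finite set $P$ of points we repeat the construction, keeping the $\alpha_p$ disjoint from one another and the pairs $\beta_p\cup\gamma_p$ disjoint from one another. This gives a link $J$.

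Call a closure $\Yb$ \emph{good} if $b_1(\Yb)=1$ and each $T_p$ is glued to itself by a fixed map acting as $-1$ on homology. The first condition says that the graph of the gluing map is transverse to a fixed Lagrangian in the homology of the boundary, so it holds generically. In a good closure, $J$ is rationally null-homologous. Let $N_p\subset\Yb$ be the mapping torus of $T_p$. Call a spin$^c$ structure $\ft$ \emph{even} if it restricts on each $N_p$ to that of the fibers. Every $\ft(x)$ is even. The knot $J_p$ is nonzero in $H_1(N_p,\partial N_p)\cong(\Z/2)^2$. So if $\ft$ is even, then $\ft+\sum k_p[J_p]$ is even exactly when all $k_p$ are even.

For $n\in\Z^P$, let $\Yb_n$ be the surgery on $J$. Let $G_n$ be the cobordism from $\Yb_n$ to $\Yb$ given by 2-handles on $0$-framed meridians. A \emph{label} is a spin$^c$ structure $\xi$ on $G_n$, and it is even if its restriction to $\Yb$ is. Labels are acted on by $H^2(G_n)\cong H_1(\Yb-J)$. The meridians $e_p$ generate a free action of $\Z^P$, whose orbits are the labels over a fixed spin$^c$ structure on $\Yb$. Write $\xi'\le\xi$ if $\xi-\xi'\in\Z_{\ge0}^P$. Two labels have the same restriction to $\Yb_n$ exactly when they differ by a combination of the surgery slopes. Set
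\[
V_n(\xi)=\HM(\Yb_n,\xi|_{\Yb_n}).
\]
Let $G_\xi:V_n(\xi)\to\HM(\Yb)$ be the cobordism map, and use its degree to grade $V_n(\xi)$ by the grading set of $\Yb$.

The handle on a $(-1)$-framed meridian of $J_p$, followed by $G_{n+e_p}$, is a blow-up of $G_n$. Let $\epsilon_p$ be the value of $c_1$ on the exceptional sphere. We identify labels for different $n$ using $\epsilon_p=1$. With suitable orientations, $\epsilon_p=1$ and $\epsilon_p=-1$ then give maps
\[
\psi^0_p:V_n(\xi)\to V_{n+e_p}(\xi),\qquad \psi^1_p:V_n(\xi)\to V_{n+e_p}(\xi+e_p),
\]
and the blow-up formula gives $G_\xi=G_\xi\psi^0_p=G_{\xi+e_p}\psi^1_p$.

For coordinates, fix a rational class $S_p$ in $G_n$ that passes once over the $p$th handle and not over the others. Let $\nu_p=-S_p\cdot S_p$, which differs from $n_p$ by a constant. Then $a_p(\xi)=\frac12(\langle c_1(\xi),S_p\rangle+\nu_p)$ is independent of $n$, and increases by one when $e_p$ is added. We say that $\xi$ is \emph{in range} if it is even and $|a_p(\xi)|\le n_p-c$ for all $p$. Here and below $c$ is a sufficiently large constant, and all $n_p\geq c$.

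\begin{lemma}\label{lem:heegaard}
Each generator $x$ of $\cD$ has a label $A(x)$ over $\ft(x)$, with the following properties.
\begin{enumerate}
\item If $\phi$ is a domain from $x$ to $y$, possibly in a multi-diagram, then $\fs(\phi)$ carries $A(x)$ to $A(y)+\sum_p n_p(\phi)e_p$, where $n_p(\phi)$ is the multiplicity at $p$.
\item If $\xi$ is in range, then $V_n(\xi)$ is isomorphic, as a graded group, to the homology of the subcomplex spanned by the $x$ with $A(x)\le\xi$.
\item If $P=\{p\}$, $\xi$ is not even, and $c\le a_p(\xi)\le n_p-c$, then $V_n(\xi)=0$.
\end{enumerate}
If we perform large surgeries on all tunnels but one and apply the lemma to the remaining tunnel, then $c$ can be chosen independently of those surgeries.
\end{lemma}

In (1), a spin$^c$ structure on a 2-handle cobordism disjoint from $J$ acts on labels by attaching the handles in the opposite order and restricting.

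\begin{proof}
This is the large surgery argument of \cite{osk}. Number the points of $\alpha_p\cap\gamma_p(n_p)\cap A_p$ as $u_1,\dots,u_{n_p}$, starting from the boundary. Call a generator of the surgered diagram \emph{inner} at $p$ if it uses one of these, and \emph{outer} otherwise. The generators that are inner at every $p$ have the form $x\times u_k$, with $k$ a multi-index.

Small triangles in the annuli give a domain of index zero from $x\times u_k$ to $x$, and hence a label. Define $A(x)$ to be the label for $k=(1,\dots,1)$. The label for general $k$ is $A(x)+\sum(k_p-1)e_p$. This is consistent as $n$ varies, because the two minimal triangles at the point $\gamma_p(n)\cap\gamma_p(n+1)$ send $u_k$ to $u_k$ and $u_{k+1}$. A domain $\phi$ from $x$ to $y$ lifts to a domain from $x\times u_k$ to $y\times u_{k+n(\phi)}$. Concatenating with small triangles in the two orders gives (1).

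Assign a label to every generator of the surgered diagram by adding, to the label of one inner generator, a difference cycle drawn along arcs that avoid the bands. This label is even. Its coordinate $a_p$ is $k_p+O(1)$ if the generator is inner at $p$, and $n_p+O(1)$ if it is outer.

Suppose that this label and an even label $\xi$ have the same restriction to $\Yb_n$. They differ by a combination of surgery slopes with even coefficients. If this is nonzero, then at a coefficient of largest size the coordinates $a_p$ differ by at least $2n_p-O(1)$. This is impossible for $\xi$ in range. So the generators for $V_n(\xi)$ are the inner generators with label $\xi$, and they correspond to the $x$ with $A(x)\le\xi$. In the situation of (3) the coefficient is odd, and the same estimate shows that there are no generators.

By (1) and positivity, the sutured triangle map for $\xi$ takes values in the span of these $x$. When the annuli have small area, it is $x\times u_k\mapsto x$ plus terms of larger area. So it is an isomorphism of complexes onto that span, and (2) follows from Theorem \ref{thm:compare}.

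For the last assertion, the $O(1)$ terms are rational linking numbers of the remaining tunnel with difference cycles and with its own push-off. Each such cycle is one of finitely many fixed cycles, plus $\sum k_qe_q$ with $|k_q|\le n_q$. After the surgeries, the linking number with $e_q$ is $O(1/n_q)$. So these terms are uniformly bounded.
\end{proof}

Lemma \ref{lem:heegaard} gives only the dimensions of the monopole groups. We now obtain information about the maps.

\begin{lemma}\label{lem:stable}
Let $\xi$ be in range. Then each $\psi^0_p$ is an isomorphism on $V_n(\xi)$. If also $a_p(\xi)\ge c$, then the handle of $G_n$ that fills in $J_p$ induces an isomorphism from $V_n(\xi)$ to the corresponding group for $P-\{p\}$.
\end{lemma}

\begin{proof}
Let $Y'$ be the result of the surgeries on the other tunnels, and let $K=J_p\subset Y'$, with rational framing $\nu$. Write the labels of $K$ as $(\ft,a,b)$, where $\ft$ is the restriction to $Y'$ and $a+b=\nu$. Evenness now refers to $N_p$ alone. Then $\psi^0$ raises $b$ and $\psi^1$ raises $a$. The labels with the same restriction to the surgered manifold are $(\ft+k[K],a-k\nu,b+k\nu)$. The new coordinate $a$ differs from $a_p(\xi)$ by a bounded amount. All constants below are independent of the other framings. Since $U=0$, the blow-up formula gives
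\begin{equation}\label{eq:blowup}
G_{\ft,a,b}\circ\theta=G_{\ft,a,b-1}+G_{\ft,a-1,b}.
\end{equation}

\emph{Step 1: $F=0$ for $\nu\ge c$.} The class of a rational Seifert surface for $K$, normalized to wind once along $K$, stays bounded in the relative homology of $\Yb-J$ as the other framings grow. By continuity of the Thurston norm, $K$ has a rational Seifert surface that winds $d$ times and has $-\chi\le Cd$, with $C$ uniform. Its boundary is a torus link on the 2-handle. Capping it with a Milnor fiber gives a closed surface of square $d^2\nu$ with $-\chi\le d(d-1)\nu+C'd$. Now apply (M3). In particular, for $\nu\geq c$ the map $\theta$ is injective and the total map $G$ is surjective.

\emph{Step 2: $G_{\ft,a,b}=0$ if $a\le-c$ or $b\le-c$.} We may assume $\ft$ is even, since otherwise the target vanishes. If $a\le-c$, the map factors through the group labeled $(\ft,a,b')$ for any $b'\geq b$. This group vanishes for large $b'$ by Lemma \ref{lem:heegaard}(2). If $b\le-c$, the map factors through $(\ft,a',b)$ with $a'$ large. That group also has the label $(\ft+[K],-b,a'+2b)$, so it vanishes by Lemma \ref{lem:heegaard}(3).

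\emph{Step 3: $G_{\ft,a,b}$ is an isomorphism if $a,b\ge 4c$.} By Lemma \ref{lem:heegaard} the dimensions agree, so we prove surjectivity. Let $f\ne0$ be a linear functional on $\HM(Y',\ft)$. Let $d_\nu$ be the dimension of the span of the $f\circ G_{\ft,a,b}$ with $a+b=\nu$. Only finitely many of these are nonzero. So by \eqref{eq:blowup}, composing with $\theta$ maps the span for $\nu+1$ onto the span for $\nu$. The kernel contains $f\circ G$, which is nonzero for $\nu\ge c$ by Step 1. Hence $d_\nu\ge\nu-c$.

Suppose that $f\circ G_{\ft,a,b}=0$ with $a,b\ge4c$, and put $\nu=a+b-4c$. Every $G_{\ft,a',\nu-a'}$ with $a-4c\le a'\le a$ factors through $G_{\ft,a,b}$. Together with Step 2, this gives $d_\nu\le\nu+2c-4c$, a contradiction. This proves the second assertion.

\emph{Step 4.} Let $y$ have label $(\ft,a,b)$, with $|a|\le\nu-4c$, and suppose $\psi^0y=0$. Then $G_{\ft,a,b}\,y=0$. By Step 2, the maps $G$ for the other labels of this summand also kill $y$.

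The map $\theta^r$ is induced by handles on $r$ parallel meridians. Its spin$^c$ structures are indexed by $(k_1,\dots,k_r)\in\Z^r$, where the $i$th handle has $\epsilon=1-2k_i$. Two of the handles form a sphere of square $-2$, and the reflection in this sphere is a diffeomorphism exchanging their indices. Take $r$ to be a power of $2$. Then the terms cancel in pairs, except for the terms $\sigma_k^r$ with all indices equal to $k$. Each $\sigma_k^r$ factors through $\sigma_k^1$. So $\sigma^r_0y=0$, and $\sigma_k^ry=0$ for all $k$ outside a finite set independent of $r$.

For $k\ge1$, the class $\sigma_k^ry$ has a label with coordinates $(a-(k-1)\nu+r,\;b+(k-1)\nu)$. For $k\le-1$, it has one with coordinates $(a-k\nu,\;b+k\nu+r)$. For large $r$, the corresponding map $G$ is injective by Step 3. By the blow-up formula, its value on $\sigma_k^ry$ is the value of one of the maps $G$ on $y$, which is zero. Thus $\theta^ry=0$, and $y=0$ by Step 1. So $\psi^0$ is injective, and the dimensions agree by Lemma \ref{lem:heegaard}.
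\end{proof}

We write $V(\xi)$ for the stable value of $V_n(\xi)$ as $n\to\infty$.

\section{The filtration: construction}\label{sec:construct}

Let $L\subset\Yb$ be a framed link disjoint from $J$ and the $N_p$, such that all the surgeries $\Yb(I)$ are good closures of diagrams with the given tunnels. We allow $L$ to be empty. We now lift $C(\Yb,L)$ to a cube over $\F[v]=\F[v_p:p\in P]$.

In $\Yb_n$, consider the cube for $L$ together with one $(-1)$-framed meridian of each $J_p$. Its vertices are pairs $(I,m)$ with $m\in\{0,1\}^P$, and the manifold at $(I,m)$ is $\Yb(I)_{n+m}$. Put
\[
X_n=\bigoplus_{I,m}\ \bigoplus_{\xi\text{ even}}C\big(\Yb(I)_{n+m},\xi\big)\otimes\F[v].
\]
Give the summand $(I,m,\xi)$ the label $\xi+\sum_p(1-m_p)e_p$, and let $v_p$ raise labels by $e_p$ and preserve degree.

Consider a face from $(I,m)$ to $(I',m')$. Its cobordism, followed by $G_{n+m'}$, is diffeomorphic to $G_{n+m}$ followed by $W_{II'}$, blown up once for each $p$ with $m_p<m_p'$. So three pieces of data determine a spin$^c$ structure on the face and a label at its end: a label $\xi$, a compatible spin$^c$ structure $\fs$ on $W_{II'}$, and the values $\epsilon_p$. We keep only the components with every $\epsilon_p=\pm1$, and multiply each by $\prod_{\epsilon_p=1}v_p$. This condition is preserved by restriction to subfaces and by gluing. By (M1), these components define a differential on $X_n$. The $\fs$-component is homogeneous: it carries the label of an element to the translate of that label by $\fs$.

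One more meridian of $J_p$, with $\epsilon=1$, gives a homogeneous chain map $X_n\to X_{n+e_p}$ in the same way. Choose a sequence of such maps in which every $n_p\to\infty$, choosing the analytic data inductively. Let $X(P)$ be the mapping telescope. It is a cube, indexed by $I$, of complexes $X(P)_I$ of free $\F[v]$-modules. For $P=\emptyset$ we take $C(\Yb,L)$ itself. When $L$ is empty, define
\[
\cK(\Yb,P)=H_*\big(X(P)/(v_p:p\in P)\big).
\]

\begin{proposition}\label{prop:model}
\begin{enumerate}
\item The homology of $X(P)_I$ in label $\xi$ is the group $V(\xi)$ for $\Yb(I)$. The group $\cK(\Yb(I),P)$ is finite dimensional.
\item There is a homogeneous equivalence $\cM\to X(P)$, where $\cM$ is a cube of finitely generated free $\F[v]$-modules and $\cM_I/(v)=\cK(\Yb(I),P)$ has zero differential.
\item For $Q\subset P$, setting $v_p=1$ for all $p\in Q$ turns $\cM$ into a cube equivalent to $X(P-Q)$.
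\end{enumerate}
\end{proposition}

\begin{proof}
(1) For a single tunnel, the part of $X(P)_I$ in label $\xi$ is the total complex of the zigzag
\[
\cdots\xrightarrow{\psi^1}C(\xi-e_p)\xleftarrow{\psi^0}C(\xi-e_p)\xrightarrow{\psi^1}C(\xi).
\]
In the limit each $\psi^0$ is a quasi-isomorphism, by Lemma \ref{lem:stable}. So the last term includes as a quasi-isomorphism. In general we apply this to each $p$ in turn.

The variable $v_p$ acts on $V$ by $(\psi^0_p)^{-1}\psi^1_p$. The group $V(\xi)$ vanishes if some $a_p(\xi)\le-c$, and $v_p$ is an isomorphism on it if $a_p(\xi)\ge c$. The group $\cK$ is computed by the Koszul complex on the $v_p$. It is therefore supported in finitely many labels.

(2) Construct $\cM_I\to X(P)_I$ by induction over the labels, which are bounded below on the support of $V$. Suppose that the map is a quasi-isomorphism in all labels less than $\xi$. Then its cone in label $\xi$ has homology $\cK$ in label $\xi$, and we attach one cell for each element of a basis. Since $\cM_I$ is a finite cell complex, maps out of it lift up to homotopy along quasi-isomorphisms. The remaining components of the differential on $\cM$, and of the map to $X(P)$, are then constructed by the usual induction on the dimension of faces.

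(3) For $p\in Q$, extend the coordinate $m_p$ to $\{0,1,\infty\}$. The $\infty$ face has $J_p$ filled in. Keep the components into this face whose spin$^c$ structure is prescribed by the label, with $\epsilon_p=\pm1$ when the component starts at $m_p=0$. This set is preserved by reflection in the exceptional sphere. By (M1) we obtain a chain map $X_n(P)|_{v_p=1}\to X_n(P-\{p\})$. On the summands with $m_p=1$, it is the map of the filling handle. Compose these maps over $p\in Q$.

Since $\cM$ is finitely generated, its map to the telescope factors up to homotopy through $X_n$ for large $n$. Increase $n$ until a finite set of generators of each $H_*(\cM_I)$ is represented in the summands with $m=(1,\dots,1)$. At each vertex, the composite $\cM|_{v_Q=1}\to X(P-Q)$ then induces the filling map on the direct limit of the $V(\xi)$ as $a_p(\xi)\to\infty$ for $p\in Q$. This is an isomorphism by Lemma \ref{lem:stable}.
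\end{proof}

\section{The filtration: counting cells}\label{sec:count}

The groups $V(\xi)$ give a lower bound for the number of cells of $\cM_I$, through their Euler characteristics. We need a matching upper bound. In this section the genus $g$ is fixed, and is large in terms of $\cD$ and $P$.

\begin{proposition}\label{prop:bound}
Let $\cD_P$ be obtained from $\cD$ by puncturing every region that meets $P$. For every good closure,
\[
\dim\cK(\Yb,P)\le\dim\SFH(\cD_P).
\]
\end{proposition}

We first show that $\cK$ behaves like a sutured Floer homology.

\begin{lemma}\label{lem:triangle}
\begin{enumerate}
\item Suppose that three good closures form a surgery triangle, for a knot disjoint from $J$ and the $N_p$. Then $\cK$ of any one is the homology of the cone of the edge map between the other two, taken modulo $(v)$.
\item The dimension of $\cK(\Yb,P)$ does not depend on the good closure.
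\end{enumerate}
\end{lemma}

\begin{proof}
(1) Add a coordinate $\{0,1,\infty\}$ for the knot to the construction of Section \ref{sec:construct}. It suffices to check the quasi-isomorphism at each $n$ and $m$. There we have the complex of (M2), with each spin$^c$ summand repeated once for each of its labels.

The change in $a_p$ under a cobordism is, up to a constant, half the evaluation of $c_1$ on the product of the dual knot of $J_p$ with an interval, capped off by rational Seifert surfaces. This is the weight used in the local system of that dual knot. Choose a real combination of the dual knots with rationally independent coefficients. Our complex is then a direct summand of the complex with these local coefficients, and (M2) applies.

(2) Two good gluings differ by a word in Dehn twists about non-separating curves in $R-\bigcup T_p$. Some intermediate closures may have $b_1>1$. Compose every gluing in the sequence with a twist about a curve in a generic homology class. This lowers $b_1$ for each bad closure and keeps the good ones good. After repeating this finitely often, we obtain a path of good closures in which each step is one twist.

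Each step is an edge of a surgery triangle whose third term has compressible $R$. As in (1), its map is a quasi-isomorphism at each $n$ and $m$, and hence on $\cK$.
\end{proof}

Accordingly we write $\dim\cK(\cD,P)$.

\begin{lemma}\label{lem:hole}
Let $\cD'$ be obtained from $\cD$ by puncturing the surface at one more point $q$, away from all the curves. Then $\dim\cK(\cD,P)\le\dim\cK(\cD',P)$.
\end{lemma}

\begin{proof}
Construct a tunnel at $q$, and let $\Gamma_n$ be the diagram with $\beta_q$ replaced by $\gamma_q(n)$. We bound the growth of $\dim\cK(\Gamma_n,P)$ from both sides.

Draw $\gamma_q(n+1)$ parallel to $\gamma_q(n)$ outside $A_q$, with their one crossing on the band. Between $A_q$ and that crossing, the two curves bound a thin strip. Puncture this strip. For either curve alone the puncture lies in a region that already meets the boundary, so it only adds a product handle. The third curve of the surgery triangle is isotopic to $\beta_q$ in the unpunctured surface. The strip opens into the side of $\beta_q$ facing away from the deleted disc. So the third diagram is $\cD'$, stabilized and with product handles attached. This is a bypass triangle, as in \cite{bs2,ly}. Choosing a gluing that is good for all three diagrams, Lemma \ref{lem:triangle} gives
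\[
\dim\cK(\Gamma_{n+1},P)\le\dim\cK(\Gamma_n,P)+\dim\cK(\cD',P).
\]

For the lower bound, take a good closure for $P\cup\{q\}$. Let $\xi$ be one of the finitely many labels that support $\cK(\cD,P)$. Extend it over the handle at $q$, with $c\le a_q\le n-c$. The extension restricts to a label $\xi'$ for the tunnels $P$ in the closure of $\Gamma_n$. The filling handle at $q$ gives a chain map from the part of $X(P)/(v)$ for $\Gamma_n$ in label $\xi'$ to the part for $\cD$ in label $\xi$. By Lemma \ref{lem:stable}, it is a quasi-isomorphism for each $m$, once the framings on $P$ are large.

Distinct pairs $(\xi,a_q)$ give distinct labels $\xi'$. Otherwise two extensions would differ by an even multiple of the surgery slope at $q$, which changes $a_q$ by at least $2n-O(1)$. Hence
\[
\dim\cK(\Gamma_n,P)\ge(n-2c-1)\dim\cK(\cD,P).
\]
All these dimensions are finite. Divide by $n$ and let $n\to\infty$.
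\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
By Lemma \ref{lem:hole}, we may puncture the surface on both sides of each $\alpha_p$, just outside $A_p$. The new diagram, which we still call $\cD$, has the Floer homology of $\cD_P$. We compute $\cK$ for it in a convenient closure.

Let $\varphi_p$ be the cohomology class dual to a short arc joining the two punctures across $\alpha_p$, minus the cocore of the band of $\alpha_p$. It vanishes on all attaching curves, including every $\gamma_q$. It vanishes on the difference of two generators that are both inner or both outer at $p$, and is $\pm1$ on the difference of an inner and an outer generator. Also choose an integral class $\varphi$ on the sutured manifold, vanishing on the $T_p$, which is nonzero on every non-torsion difference of generators of $\cD$.

Assign a different large prime to each of these classes. Modulo its prime, extend each class over the auxiliary surface so that its restrictions to both copies of $R$ are nonzero. The symplectic group is transitive on nonzero vectors, and the mapping class group surjects onto it modulo any product of primes. So we can choose the gluing to make every class extend to the closure, modulo its prime. Congruence classes are Zariski dense, so the closure can also be taken to be good.

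Because $\varphi$ extends, two generators with the same $\ft$ have torsion difference, and hence the same label. Call this label $A(\ft)$. By Lemma \ref{lem:heegaard}, for $\xi$ over $\ft$ the group $V(\xi)$ has the dimension of $\HM(\Yb,\ft)$ if $\xi\ge A(\ft)$, and is zero otherwise.

We claim that $G_\xi$ is injective. It suffices to fill one tunnel $p$ at a time, so we use the notation in the proof of Lemma \ref{lem:stable}. Suppose that $G_{\ft,a,b}\,y=0$ for a label in range. By Step 2 there, all the maps $G$ kill $y$. By exactness $y=\theta y'$. By \eqref{eq:blowup} and finiteness, all the maps $G$ kill $y'$ as well. Repeating, we find that $y$ comes from the surgery with $n_p=0$.

The class $\varphi_p$ vanishes on the meridian and longitude of $J_p$. So it splits all of these exact triangles, separating the spin$^c$ structures of the inner generators from those of the outer ones. The class $y$ lies in the inner part, and for $n_p=0$ there are no inner generators. By Theorem \ref{thm:compare}, $y=0$.

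Thus $\bigoplus_\xi V(\xi)$ is a free $\F[v]$-module of rank $\dim\HM(\Yb)=\dim\SFH(\cD_P)$. This rank is the dimension of $\cK$.
\end{proof}

\section{The link surgery spectral sequences: comparison}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: reduction to rational homology spheres.} Let $L'$ consist of two parallel copies of a link that generates $H_1(Y-L)$, with very large framings. In both theories, totalizing the cube of $L\cup L'$ in the $L'$ directions gives a cube equivalent to that of $L$. This is the convergence argument of \cite[Section 7]{bloom} and \cite[Section 4]{osz}, applied with the filtration by the $L$ coordinates.

Large surgery on a link that spans rational first homology yields a rational homology sphere. So after replacing $L$ by $L\cup L'$, we may assume that $Y(I)$ is a rational homology sphere for every $I\in\{0,1,\infty\}^l$ with at most one coordinate $\infty$.

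Choose a nice multi-diagram. Let $P$ contain one point in each region away from $\partial\Sigma$. Construct the tunnels, keeping each $\gamma_p$ disjoint from all the curves $\eta$. Choose a good closure, which has the form $\Yb(I)=Y(I)\#Z$. By admissibility there are only finitely many non-negative domains between generators. We take $g$ so large that $2g-2$ exceeds $l$ plus the index of each of them.

Let $\cM$ be the cube of Proposition \ref{prop:model}. By part (3) of that proposition and Proposition \ref{prop:tilde}, the cube $\cM|_{v=1}$ is equivalent to $X^{\HM}(Y,L)$. We show that it is the cube of Corollary \ref{cor:hf}.

\emph{Step 2: the cells.} Distinct generators of $\cD(I)$ have distinct labels. Indeed, by Lemma \ref{lem:heegaard}(1), two generators with the same label are joined by the zero domain. The Euler characteristic of $\cK$ in label $\xi$ is
\[
\sum_{m\in\{0,1\}^P}(-1)^{|m|}\chi\big(V(\xi-m)\big).
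\]
By Lemma \ref{lem:heegaard}(2), this is $(-1)^{\gr(x)}$ if $\xi=A(x)$, and zero otherwise. By Proposition \ref{prop:bound}, $\dim\cK$ is at most the number of generators. So $\cM_I$ has exactly one cell for each generator $x$, with label $A(x)$ and with the parity of $\gr(x)$. We call this cell $x$ too.

The spin$^c$ structures on $W_{II'}$ that join $\ft(x)$ to $\ft(y)$ correspond bijectively to the domains $\phi$ from $x$ to $y$. By Lemma \ref{lem:heegaard}(1) and homogeneity, the corresponding term of the differential is a multiple of $\prod_pv_p^{n_p(\phi)}$. Write $\#\phi\in\F$ for its coefficient. Since exponents are non-negative,
\begin{equation}\label{eq:positive}
\#\phi=0\quad\text{unless}\quad\phi\ge0.
\end{equation}

\emph{Step 3: bigons and rectangles contribute.} Let $Q$ be an empty bigon or rectangle from $x$ to $y$ in $\cD(I)$. In $\cM_I$, set $v_p=1$ for $p\in Q$ and $v_p=0$ otherwise. By Proposition \ref{prop:model}(3), the resulting complex has homology $\cK(\Yb(I),P-Q)$. It splits over the classes of Lemma \ref{lem:disc}, and each class contributes at least the absolute value of its Euler characteristic.

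By Proposition \ref{prop:bound} and Lemma \ref{lem:disc}, the total dimension is at most the sum of these absolute values. Hence the class $\{x,y\}$ is acyclic. By \eqref{eq:positive} its only possible arrow is from $x$ to $y$, so $\#Q=1$.

\emph{Step 4: strips contribute.} Let $Q$ be an empty strip along the edge from $I$ to $I'$, and specialize the variables in the same way. No nonzero domain of $\cD(I)$ or $\cD(I')$ is supported in $Q$. So both vertex differentials vanish. The edge map can join only pairs of generators that are related by an initial portion of the strip, and these pairs are disjoint. The cone of the edge map therefore has homology of dimension $u+2u'$. Here $u$ is the number of unpaired generators, and $u'$ is the number of pairs whose coefficient is zero.

By Lemma \ref{lem:triangle}(1), this homology is $\cK$ of the third filling, with tunnels $P-Q$. The diagram for the third filling uses $\eta^i_\infty$. Its generators are those of $\cD(I)$ together with those of $\cD(I')$, and $Q$ becomes a bigon. The classes of Lemma \ref{lem:disc} are exactly the pairs and the unpaired generators. So that lemma and Proposition \ref{prop:bound} give $u+2u'\le u$. Thus $u'=0$, and $\#Q=1$.

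\emph{Step 5: the degrees.} We show by induction on $A(x)$ that the cell $x$ has degree $\gr(x)$. Suppose this holds for all cells with smaller label. A nonzero term $\#\phi$ between two of them has $\ind(\phi)\equiv1$ modulo $2g-2$. By \eqref{eq:positive} and the choice of $g$, it has $\ind(\phi)=1$. By Lemma \ref{lem:index} and Step 3, these cells span a complex identical to the corresponding Heegaard Floer subcomplex.

Attaching a cell of degree $d$ either adds a homology class of degree $d$ or kills one of degree $d-1$. So $d$ is determined by the graded homology before and after. After attaching $x$, the two theories have the same graded homology $V(A(x))$, by Proposition \ref{prop:model}(1) and Lemma \ref{lem:heegaard}(2). Hence $d=\gr(x)$.

\emph{Step 6: nothing else contributes.} Suppose $\#\phi\ne0$ for a domain on a face of dimension $k$. By Step 5, (M1), and Theorem \ref{thm:compare}(3), we have $\ind(\phi)\equiv1-k$ modulo $2g-2$. By \eqref{eq:positive} and the choice of $g$, we have $\phi\ge0$ and $\ind(\phi)=1-k$. So $\phi$ is an empty polygon, by Lemma \ref{lem:index}. Conversely, every empty polygon contributes, by Steps 3 and 4. Thus $\cM|_{v=1}$ is the cube of Corollary \ref{cor:hf}.
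\end{proof}

\section{Khovanov homology and branched double covers}

\begin{proof}[Proof of Theorem \ref{thm:kh}]
A diagram of $L\subset S^3$ determines a framed link in $-\Sigma(L)$, namely the preimage of a short arc at each crossing. Both spectral sequences are defined to be the link surgery spectral sequence of this framed link \cite[Section 9]{bloom}, \cite{osz}. In \cite{osz} the orientation is reversed by taking the mirror of $L$. In both cases the homological grading is the weight, shifted by the number of negative crossings. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
Enlarge $L$ as in Step 1 of Section \ref{sec:proof}; the condition on the framings can be checked homologically. Construct a nice multi-diagram and form the cube of Corollary \ref{cor:hf}. Filtered by the coordinates of the original link, it is equivalent to $X^{\HM}(Y,L)$.
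\end{proof}

For example, Bloom conjectured the higher differentials for the torus knots $T(3,6n\pm1)$, and noted that even the case of $T(3,5)$ had not been established in the monopole theory \cite[Section 9.3]{bloom}. Baldwin computed the Heegaard Floer spectral sequence for that knot \cite{baldwin}. By Theorem \ref{thm:kh}, the monopole pages $E^2$, $E^3$, and $E^4=E^\infty$ for $T(3,5)$ have ranks $7$,$3$, and $1$, in the homological gradings that Bloom predicted.

\end{document}
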